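\documentclass[10pt,reqno]{amsart}
\usepackage{amsfonts,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{remark}{Remark}
\newtheorem{example}{Example}

\newcommand{\bB}{{\mathbb B}}
\newcommand{\bC}{{\mathbb C}}
\newcommand{\bD}{{\mathbb D}}
\newcommand{\bR}{{\mathbb R}}
\newcommand{\bZ}{{\mathbb Z}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cK}{{\mathcal K}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\cV}{{\mathcal V}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Fix}{Fix}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\card}{card}

\title[Periodic orbits of H\'enon maps]{On the distribution of all periodic orbits of dissipative H\'enon maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

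\begin{document}

\begin{abstract}
Let $f$ be a polynomial automorphism of $\bC^2$ of dynamical degree $d\ge2$ whose Jacobian has modulus at most $d^{-2}$. We prove that a small Bowen ball of length $n$ contains only subexponentially many fixed points of $f^n$. The points are counted with multiplicity, and nothing is assumed about their multipliers. In particular, for every real quadratic H\'enon map with Jacobian of modulus at most $1/4$, the growth rate of the number of periodic points equals the topological entropy. We also obtain the formula for the pressure, the Bowen measure property and a large deviation bound, in each case with no periodic orbit discarded.
\end{abstract}

\maketitle

\section{Introduction}
\subsection{Motivation}
The periodic orbits of a hyperbolic basic set determine its thermodynamics. Their number grows at the rate of the entropy, their weighted sums compute the pressure, and they are distributed according to equilibrium states \cite{Bow,KH}. Without uniform hyperbolicity half of this picture survives: by Katok \cite{Kat}, a smooth surface diffeomorphism has at least as many periodic points as its entropy predicts. The other half fails, since by Kaloshin \cite{Kal} arbitrarily fast growth is generic in Newhouse domains.

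The general results therefore discard some orbits. Gelfert and Wolf \cite{GW1,GW2} retain those which satisfy uniform hyperbolicity estimates. For $C^\infty$ surface diffeomorphisms, Burguet \cite{Bur1} retains all saddles whose exponents are bounded away from zero, and Liao and Tong \cite{LT1,LT2} have found precise asymptotics for such orbits.

We ask whether anything has to be discarded in the standard example, the H\'enon family. A complex H\'enon map of degree $d$ has $d^n$ points of period $n$, counted with multiplicity \cite{FM}. They equidistribute to the measure of maximal entropy \cite{BLS2}, and do so exponentially fast \cite{DDK}. These theorems, however, allow clusters of $e^{cn}$ nearly neutral points with small $c>0$. Such clusters could dominate a weighted sum, or the count of real periodic points. The same difficulty is known in one complex variable \cite{BMS,PRS}, where Przytycki \cite{Prz} recently overcame it for quadratic polynomials. We show that such clusters do not exist for any moderately dissipative H\'enon map.

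\subsection{Statement of the results}
Let $f$ be a polynomial automorphism of $\bC^2$ with dynamical degree $d\ge2$ and Jacobian $b$. We assume throughout that
\begin{equation}\label{diss}
|b|\le d^{-2}.
\end{equation}
Let $K$ be the compact set of points with bounded orbit, and let $\mult_n(z)$ be the multiplicity of $z$ as a fixed point of $f^n$. Our main result (Theorem~\ref{main}) states that for every $\eta>0$ there is $r>0$ such that, for all large $n$, every Bowen ball $B_n(p,r)$ with $p\in K$ satisfies
\[
\sum_{z\in\Fix(f^n)\cap B_n(p,r)}\mult_n(z)<e^{\eta n}.
\]

If $f$ has real coefficients, it follows that
\begin{equation}\label{bowen}
\limsup_{n\to\infty}\frac1n\log^+\card\big(\Fix(f^n)\cap\bR^2\big)=h_{\rm top}(f|K\cap\bR^2)
\end{equation}
(Theorem~\ref{real}). No parameter is excluded. More generally, on $K$ and on $K\cap\bR^2$ we have
\[
P_{\rm top}(\varphi)=\limsup_{n\to\infty}\frac1n\log\sum_{f^nz=z}\exp S_n\varphi(z)
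\]
for every continuous potential with $P_{\rm top}(\varphi)>\max_\mu\int\varphi\,d\mu$ (Theorem~\ref{pressure}). A unique equilibrium state of such a potential is a Bowen measure for the set of all periodic points (Theorem~\ref{equi}). The large deviation upper bound holds as well (Theorem~\ref{ld}).

The proof of Theorem~\ref{main} goes as follows. If a Bowen ball contains too many fixed points, then $f^n$ is doubly exponentially close to the identity on part of an algebraic curve. We run Brownian motion on this curve. A flux estimate shows that the motion spreads over exponentially many Bowen balls. On the other hand, dissipation provides an iterate which sends a long stretch of the motion into a tiny ball with thin preimages. We prove that a connected set of this kind is covered by subexponentially many Bowen balls.

Several ingredients are borrowed. Lemma~\ref{discs} is a holomorphic form of Yomdin's local volume estimate \cite{Yom}. The use of a Wiman--Beurling estimate on stable manifolds, and with it the threshold \eqref{diss}, comes from Dujardin and Lyubich \cite{DL}. The separation of active and neutral times in Lemma~\ref{wiman} is modelled on \cite{BCS,Bur2}. The passage from a local count to equidistribution follows \cite{Bur1}, and the large deviation argument is that of \cite{Kif,GW2}.

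Section 2 fixes notation. Section 3 studies connected sets with bounded past, and Section 4 proves the main estimate. Sections 5 and 6 contain the applications.

\section{Notions from complex dynamics}

Our results are invariant under conjugation. By \cite{FM} we may thus assume that $f$ is a composition of maps $(x,y)\mapsto(p(x)-ay,x)$ with $\deg p\ge2$. We recall some facts from \cite{FM,BS}. Let $K^+$ and $K^-$ be the sets of points with bounded forward and backward orbit, so that $K=K^+\cap K^-$. There is a continuous plurisubharmonic function $G^-\ge0$ with zero set $K^-$ and $G^-\circ f^{-1}=d\cdot G^-$. The set $\Fix(f^n)$ is finite.

For large $R_0$, the map $f$ sends $\{|x|\ge R_0,\ |y|\le2|x|\}$ into its subset $\{|y|\le|x|\}$ and at least doubles norms there. The same holds for $f^{-1}$ with $x$ and $y$ exchanged. Hence there is a ball $\bB=B(0,R)\supset K$, with $R\ge10$, such that
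\begin{equation}\label{filt}
\|f^nz-z\|\le1\quad\Longrightarrow\quad f^jz\in\bB\ \text{ for }0\le j\le n.
\end{equation}
Let $L\ge2$ bound the first and second derivatives of $f^{\pm1}$ on $5\bB$. We write
\[
B_{\pm n}(p,r)=\{z\colon\|f^{\pm j}z-f^{\pm j}p\|\le r\text{ for }0\le j\le n\}.
\]
It is understood that $r\le1$ and that the orbit segment of $p$ lies in $3\bB$. Constants $C,c>0$ may change from line to line, but never depend on the length of an orbit segment. We normalize $dd^c\log|\zeta|=\delta_0$.

We use Beurling's estimate \cite{GM} in the following form. If $v\ge0$ is subharmonic near $0$ and vanishes on a nondegenerate continuum containing $0$, then $v(\zeta)=O(|\zeta|^{1/2})$.

\begin{lemma}\label{discs}
For every $\eps>0$ there is $r_0>0$ such that for each $r\le r_0$ there is $C$ with the following property. For every holomorphic $\psi\colon\bD\to100\bB$ and every $B=B_{-m}(p,r)$, the set $\frac12\bD\cap\psi^{-1}(B)$ is covered by at most $Ce^{\eps m}$ discs $D$ with $2D\subset\bD$ and
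\[
\diam f^{-j}\psi(2D)\le r\quad\text{for }0\le j\le m.
\]
\end{lemma}

\begin{proof}
Let $M$ be a large integer and $r_0=L^{-M}$. For $m=0$ a bounded number of discs suffices. Suppose that $D$ satisfies the conclusion up to time $j$ and meets $S=\psi^{-1}(B)$. We cover $D\cap S$ by $O(M^5)$ discs which satisfy it up to time $\min(j+M,m)$, with an implied constant depending only on $f$. The lemma follows by induction if $M$ is large.

Normalize $D$ to be the unit disc. For each new time $i$ and each coordinate $w$ of $f^{-i}\psi-f^{-i}p$ put $F=2+w/r$. Then $|F|\le L^M+3$ on $2D$ and $1\le|F|\le3$ on $D\cap S$. By Jensen's formula each $F$ has $O(M)$ zeros in $\frac74D$. Let $\rho(\tau)$ be the minimum of $1$ and the distance from $\tau$ to all these $O(M^2)$ zeros. The Borel--Carath\'eodory inequality gives $|F'/F|=O(M/\rho)$ on $\frac32D$, and Cauchy's estimate gives $\rho\ge cL^{-M}$ on $D\cap S$.

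Cover $D\cap S$ by discs with centers $\tau\in D\cap S$ and radii $c'\rho(\tau)/M$. For each zero and each of the $O(M)$ dyadic ranges of $\rho$ we need $O(M^2)$ discs. If $c'$ is small, every $F$ oscillates by at most $1/2$ on the doubled discs.
\end{proof}

Write $f^j=(x_j,y_j)$ and $\beta=\sum_{j=0}^n(f^j)^*dd^c\|z\|^2$. For $i\le j\le n$, Lemma~\ref{discs} applied to a line shows that $f^i(B_n(p,r)\cap\{x_j=a\})$ has area at most $Ce^{\eps n}$. The same holds with $y_j$ in place of $x_j$. Integrating over $a$ we obtain, for $r\le r_0$,
\begin{equation}\label{vol}
\int_{B_n(p,r)}\beta\wedge\beta\le Cn^2e^{\eps n}.
\end{equation}

\section{Connected sets with bounded past}

In this section we show that certain connected sets have few backward itineraries. We begin with paths in a holomorphic disc. For $\psi\colon\bD\to100\bB$ holomorphic, let $Y_m(\psi)$ be the set of $\tau\in\frac12\bD$ which are joined to the circle of radius $3/4$ by a path $\Gamma$ with $f^{-j}\psi(\Gamma)\subset3\bB$ for $0\le j\le m$.

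\begin{lemma}\label{wiman}
For all $\eps,r>0$ there is $C$ such that every set $\psi(Y_m(\psi))$ is covered by at most $Ce^{\eps m}$ balls $B_{-m}(\cdot,r)$.
\end{lemma}

\begin{proof}
We may assume that $r$ is so small that Lemma~\ref{discs} holds with $\eps/2$. If the assertion fails, there are $m\to\infty$, maps $\psi=\psi_m$ and sets $E_m\subset Y_m(\psi)$ with $\card E_m\ge e^{\eps m}$ and $\psi(\tau')\notin B_{-m}(\psi(\tau),r)$ for distinct $\tau,\tau'\in E_m$.

\emph{Step 1: a limit measure.} For $\tau\in E_m$ let $t_j$ be the largest integer power of $2$, at most $1/8$, with $\diam f^{-i}\psi(D(\tau,t_j))\le r$ for all $0\le i\le j$. By the Schwarz lemma, $t_0\ge c$ and $t_{j+1}=2^{-a_j}t_j$ with $0\le a_j\le a$ for a constant $a$. Put $\chi_j(\zeta)=f^{-j}\psi(\tau+t_j\zeta)$.

Extend $(\chi_j,a_j)$ arbitrarily to $j\in\bZ$. This gives a point of a compact shift space, where the maps $\chi_j\colon\bD\to\overline{4\bB}$ carry the locally uniform topology. Choose $\tau$ uniformly in $E_m$, and let $\mu_{m,j}$ be the law of the sequence shifted by $j$. Along a subsequence, $\mu_m=\frac1m\sum_{0\le j<m}\mu_{m,j}$ converges to a shift-invariant measure $\mu$. Almost every sequence satisfies:
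\begin{itemize}
\item[(i)] $\chi_{j+1}(\zeta)=f^{-1}\chi_j(2^{-a_j}\zeta)$ and $\diam\chi_j(\bD)\le r$;
\item[(ii)] $G^-\circ\chi_j$ vanishes on a continuum joining $0$ to $\{|\zeta|=1/2\}$;
\item[(iii)] if $i<j$ and $a_i,a_j>0$, then $\chi_i$ is not constant.
\end{itemize}
Indeed, (ii) is the limit of the bound $G^-\circ f^{-j}\psi\le Cd^{j-m}$ on $\Gamma$. Property (iii) follows from the closed condition $\diam f^{i-j-1}\chi_i(\frac12\bD)\ge r$. The map $\pi$ sending a sequence to $\chi_0(0)$ semiconjugates the shift to $f^{-1}|K$. Let $U$ be the invariant set of sequences with some $a_j>0$.

\emph{Step 2: $\pi_*(\mu|_U)$ has zero entropy.} Suppose that an ergodic component of $\mu|_U$ projects to a measure of positive entropy. By Ruelle's inequality its exponents satisfy $\lambda^+>0$, and hence
\[
\lambda^-=\log|b|-\lambda^+<-2\log d.
\]
Take a typical sequence and put $z=\chi_0(0)$. The positive $a_j$ have positive frequency in both directions, and no $\chi_j$ is constant. By (i) and the Schwarz lemma there is $\lambda>0$ with $\|f^i\chi_0(\zeta)-f^iz\|\le C|\zeta|e^{-\lambda i}$ for $i\ge0$. By Pesin's stable manifold theorem (see \cite[Section 2]{BLS1}), the germ of $\chi_0$ at $0$ therefore lies in the local stable manifold of $z$, which is an embedded holomorphic disc.

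Write $\chi_0(\zeta)=z+v\zeta^\nu+\cdots$ with $v\ne0$. Then $v$ is a stable vector. Beurling's estimate in the stable manifold and (ii) give $G^-\chi_0(\zeta)=O(|\zeta|^{\nu/2})$. Let $s_j=a_0+\dots+a_{j-1}$. The $\nu$-th Taylor coefficient of $\chi_j$ is $2^{-\nu s_j}Df^{-j}v$, and it is bounded. So $2^{-\nu s_j}\le e^{j\lambda^-+o(j)}$, and
\[
\sup_{\bD}G^-\circ\chi_j=O\big(d^j2^{-\nu s_j/2}\big)\le e^{j(\log d+\lambda^-/2)+o(j)}\longrightarrow0.
\]
By invariance, $G^-\circ\chi_j\equiv0$ for all $j$, almost surely. The formula $\chi_0(\zeta)=f^{-i}\chi_{-i}(2^{-a_{-i}-\dots-a_{-1}}\zeta)$ now extends $\chi_0$ to a nonconstant entire curve in $K^+\cap K^-$. This contradicts Liouville's theorem.

\emph{Step 3: counting.} Let $\cP$ be a finite partition of $\overline{4\bB}$ into sets of diameter less than $r$ with $\pi_*\mu$-null boundaries, and let $\cP^q=\bigvee_{i=0}^qf^i\cP$. For a finite measure $\lambda$ on sequences, of mass $|\lambda|$, put $\cH_q(\lambda)=|\lambda|\,H_{\pi_*\lambda/|\lambda|}(\cP^q)$. This functional is nonnegative, concave and homogeneous, hence superadditive and monotone. Let $U_q=\{a_0+\dots+a_{q-1}>0\}$.

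Let $Q_j(\tau)$ be the dyadic square of side $t_j/16$ containing $\tau$. Distinct points of $E_m$ have distinct $Q_m$, so $H(Q_m)\ge\eps m$. If $a_j=\dots=a_{j+q-1}=0$, then $Q_{j+q}=Q_j$.

In general, fix $Q_j$ and the element of $\cP^q$ containing $f^{-j}\psi(\tau)$. Apply Lemma~\ref{discs} to $f^{-j}\psi$ on the disc of radius $t_j/2$ concentric with $Q_j$. We find that $\tau$ lies in one of $Ce^{\eps q/2}$ discs $D$, and that $t_{j+q}$ is at least half the radius of $D$. Since $t_{j+q}$ takes at most $aq+1$ values, there are at most $Cqe^{\eps q/2}$ possibilities for $Q_{j+q}$. Hence
\[
H(Q_{j+q}\mid Q_j)\le\cH_q(\mu_{m,j}|_{U_q})+\eps q/2+\log(Cq).
\]
Sum over $j$ in each residue class modulo $q$, average over the classes, and let $m\to\infty$. Since $U_q$ is clopen and contained in $U$, we get
\[
\eps\le\frac1q\cH_q(\mu|_U)+\frac\eps2+\frac{\log(Cq)}q.
\]
By Step 2 the right side tends to $\eps/2$ as $q\to\infty$, a contradiction.
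\end{proof}

Next we allow the connected set to lie merely close to a curve.

\begin{lemma}\label{curve}
For all $\eps,r>0$ there is $C$ with the following property. Let $\cV$ be an algebraic curve of degree at most $D$. Let $A$ be a path-connected set within distance $D^{-3}L^{-5m}$ of $\cV$, with $f^{-j}A\subset2\bB$ for $0\le j\le m$. Then $A$ is covered by at most $CD^7e^{\eps m}$ balls $B_{-m}(\cdot,r)$.
\end{lemma}

\begin{proof}
We may assume that $m$ is large and that $\cV=\{P=0\}$ with $P$ squarefree. Choose $y_0$ with $|y_0|=4R$ and $P(\cdot,y_0)\not\equiv0$. Let $X\subset\bC$ consist of the zeros of $P(\cdot,y_0)$, the zeros of the leading coefficient and of the discriminant of $P$ in $y$, and the first coordinate of one point of $A$. Then $\card X\le CD^2$.

Over a disc of radius $t$ avoiding $X$, the curve consists of at most $D$ graphs $y=\phi_k(x)$. Each of the functions $F=\phi_k-\phi_l$ ($k\neq l$) and $F=\phi_k-y_0$ is zero-free. By B\'ezout's theorem it is constant or takes each value at most $D^2$ times. Bloch's theorem for $\log F$ thus gives $|F'/F|\le CD^2/t$ at the center.

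Consequently $\{|x|\le2R\colon\dist(x,X)\ge L^{-2m}\}$ is covered by $CmD^6$ discs $\frac12\Delta$ with the following properties. The radius of $\Delta$ is between $cD^{-2}L^{-2m}$ and $1$, the disc $2\Delta$ avoids $X$, and each $|F|$ varies by at most a factor $2$ on $2\Delta$. The graphs which meet $3\bB$ over $2\Delta$ then lie in $100\bB$ and have slope at most $CD^2L^{2m}$ over $\frac32\Delta$. So every point of $A$ over $\Delta$ is within vertical distance $\rho=CD^{-1}L^{-3m}$ of one of these graphs.

Let $z\in A$ lie over $\frac12\Delta$. Since some point of $A$ lies over $X$, there is a path in $A$, over $\Delta$, from $z$ to a point over $\partial(\frac34\Delta)$. Two graphs which are $\rho$-close to the same point of the path are $4\rho$-close over all of $\Delta$. By connectedness, the whole path stays within $5D\rho=CL^{-3m}$ of a single graph. Parametrize this graph over $\Delta$ by $\psi$. The vertical projection of $z$ lies in $\psi(Y_m(\psi))$, and its first $m$ preimages are $CL^{-2m}$-close to those of $z$. Lemma~\ref{wiman} therefore covers all such points $z$ by $CmD^7e^{\eps m/2}$ balls.

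Now exchange $x$ and $y$. The points left uncovered by both arguments lie in $CD^4$ bidiscs of radius $L^{-2m}$, each of which requires one ball.
\end{proof}

The following proposition is the main result of this section. Its hypothesis says that the preimages of a small ball stay thin along $A$.

\begin{proposition}\label{thin}
Let $\kappa,\eps,r>0$ and let $n$ be sufficiently large. Let $A$ be path-connected, with $f^jA\subset2\bB$ for $0\le j\le n$ and $f^nA\subset B(p,\sigma)$, where $\sigma\ge L^{-2n}$. Assume that for all $0\le j\le n$ and $z\in f^jA$,
\begin{equation}\label{thinhyp}
B(z,e^{-\kappa n})\not\subset B_{n-j}(z,1)\cap f^{j-n}B(p,3\sigma).
\end{equation}
Then $A$ is covered by at most $e^{\eps n}$ balls $B_n(\cdot,r)$ with centers in $A$.
\end{proposition}

\begin{proof}
Put $\rho=e^{-\kappa n}$ and $M=\lceil4/\kappa\rceil$. Let $\eps'>0$ be small in terms of $\kappa$ and $\eps$. Decrease $r$ so that Lemma~\ref{discs} holds with $\eps'$ for the radius $2L^Mr$.

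We claim that there is a family of boundedly many horizontal and vertical lines with the following property. For every $z\in f^jA$ there are $l\le n-j$ and $w\in B_l(z,L^Mr)$ such that $\|w-z\|\le\rho^{1/2}$ and $f^lw$ lies on one of the lines.

Let $t_i$ be the largest radius with $B(z,t_i)\subset B_i(z,r)$. Then $t_0=r$ and, by the Schwarz lemma, $t_i/L\le t_{i+1}\le t_i$.

Suppose first that $t_{n-j}\ge\rho^{3/4}$. By \eqref{thinhyp}, some coordinate $F$ of $f^{n-j}-p$ satisfies $|F(z')|\ge2\sigma$ at a point $z'\in B(z,\rho)$, while $|F(z)|\le\sigma$. In particular $\sigma\le r$, so $|F|\le2$ on $B(z,\rho^{3/4})$. If $F$ had no zero in this ball, Harnack's inequality for $\log(2/|F|)$ would give $\log2\le Cn\rho^{1/4}$, which is false. So the claim holds with $l=n-j$ and a line through $p$.

Suppose next that $t_{n-j}<\rho^{3/4}$. By the choice of $M$ there are $i<l\le\min(i+M,n-j)$ with $t_i\le\rho^{1/2}$ and $t_l\le t_i/2$. After decreasing $l$, we may assume that $\|f^lz'-f^lz\|\ge r$ for some $z'$ with $\|z'-z\|\le t_i/2$. By Bloch's theorem, some coordinate of $f^l$ maps $B(z,t_i)$ onto a set containing a disc of radius $cr$. This disc contains a point of the lattice $cr\bZ[\sqrt{-1}]$. Since $B(z,t_i)\subset B_l(z,L^Mr)$, the claim follows.

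Let $N_j$ be the least number of sets covering $f^jA$ whose first $n-j$ images, and the sets themselves, have diameter at most $r$. For each of these sets, each $l$ and each line, Lemma~\ref{discs} shows that the corresponding points $w$ lie in $Ce^{\eps'n}$ holomorphic discs which are bounded on the doubled parameter disc. Replace each disc by its Taylor polynomial of degree $O(n)$, with error at most $\rho^{1/2}$. We see that $f^jA$ is within $2\rho^{1/2}$ of an algebraic curve of degree $D\le Cn^2N_je^{\eps'n}$.

As long as $D\le e^{\kappa n/20}$, Lemma~\ref{curve} applies for every $m\le\min(j,\kappa n/(20\log L))$ and gives
\[
N_{j-m}\le CN_jD^7e^{\eps'n}\le N_j^8e^{9\eps'n}.
\]
We have $N_n\le C$, and we reach $j=0$ in a number of steps depending only on $\kappa$. If $\eps'$ is small enough, the condition on $D$ holds at every step and $N_0\le e^{\eps n}$.
\end{proof}

\section{Periodic points in Bowen balls}

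In this section $n$ is large. We call $z$ \emph{almost periodic} if $\|f^nz-z\|\le e^{-n^2}$. By \eqref{filt}, its first $3n$ iterates then lie in $2\bB$, and $\|f^{j+n}z-f^jz\|\le e^{-n^2/2}$ for $0\le j\le2n$. Thus, for almost periodic $w,w'$, fixed $r$ and $0\le j\le n$,
\begin{equation}\label{shift}
f^jw'\in B_n(f^jw,r)\quad\Longrightarrow\quad w'\in B_n(w,2r).
\end{equation}

We measure the size of Bowen balls by
\[
\gamma(z)=\max\big\{\|\partial^\alpha f^j(z)/\alpha!\|^{1/|\alpha|}\colon0\le j\le n,\ |\alpha|\ge1\big\}\ge1.
\]
The function $\log\gamma$ is continuous and plurisubharmonic. Taylor's formula and Cauchy's estimates give, for $s\le1$,
\begin{equation}\label{gamma}
B\Big(z,\frac s{8\gamma(z)}\Big)\subset B_n(z,s),\qquad B(z,t)\subset B_n(z,1)\ \Longrightarrow\ \gamma(z)\le\frac2t.
\end{equation}
Hence for almost periodic $z$ and $0\le j\le2n$ we have $\gamma(f^jz)\le2L^n$. Moreover, $\gamma(f^jz)$ changes by a bounded factor, depending only on $f$, when $j$ changes by $1$ or by $n$ within this range.

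The first lemma says that, at a suitable time, a disc of almost periodic points is not much larger than a round ball inside its Bowen ball.

\begin{lemma}\label{bottom}
Let $\delta,C'>0$ and let $n$ be large. Let $\chi\colon\frac12\bD\to\bC^2$ be holomorphic, with almost periodic values and $\|\chi'(0)\|\ge e^{-C'n}$. Put $\chi_j=f^j\chi$. Then for some $0\le k<n$,
\[
\|\chi_k'(0)\|\,\gamma(\chi_k(0))\le e^{5\delta n}.
\]
\end{lemma}

\begin{proof}
Let $t=e^{-\delta n}$ and $m_j=\max_{|\zeta|\le t}\|\chi_j'\|$, so that $m_j\ge e^{-Cn}$ for $j\le2n$. Choose $k<n$ minimizing $m_k$. By almost periodicity, $m_j\ge m_k/2$ for all $j\le2n$.

On $\{|\zeta|\le t\}$ each $\chi_j'$ is within $e^{-n}m_j$ of a Taylor polynomial of bounded degree. Choose a circle about $0$, of radius in $[t/4,t/2]$, at distance at least $t/n^2$ from the $O(n)$ zeros of the nonzero coordinates of these polynomials. On this circle $\|\chi_j'\|\ge n^{-C}m_j$ for all $j\le2n$.

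Fix $\zeta_0$ on the circle. Put $\xi_j=\chi_j'(\zeta_0)$, and let $e_j\perp\xi_j$ satisfy $\det(\xi_j,e_j)=1$. For $|\zeta-\zeta_0|\le t^2$, Cauchy's estimate gives
\begin{equation}\label{flat}
\|\chi_j'(\zeta)-\xi_j\|\le t^{1/2}\|\xi_j\|.
\end{equation}
Let $|\zeta-\zeta_0|\le t^2/2$ and $|s|\le t^3m_k^2$. Then $f(\chi_j(\zeta)+se_j)=\chi_{j+1}(\zeta)+w$, where
\[
w=s\,Df(\chi_j(\zeta))e_j+O(|s|^2\|e_j\|^2),\qquad\|w\|\le C|s|/\|\xi_j\|.
\]
By \eqref{flat} we can write this point as $\chi_{j+1}(\zeta')+s'e_{j+1}$ with
\[
|\zeta'-\zeta|\le\frac{2\|w\|}{\|\xi_{j+1}\|}\le n^Ct^3,\qquad s'=\det(\xi_{j+1},w)+O(t^{1/2}\|\xi_{j+1}\|\|w\|).
\]
Since $\xi_{j+1}=Df(\chi_j(\zeta_0))\xi_j$ and $\det Df=b$, we get $s'=(b+o(1))s$. In particular $|s'|\le|s|$.

Every point of $B(\chi_k(\zeta_0),t^4m_k)$ has the form $\chi_k(\zeta)+se_k$ with $|\zeta-\zeta_0|\le n^Ct^4$ and $|s|\le t^3m_k^2$. So the preceding step can be repeated $n$ times, and this ball lies in $B_n(\chi_k(\zeta_0),1)$. By \eqref{gamma}, $\gamma\circ\chi_k\le2t^{-4}/m_k$ on the circle. By the maximum principle the same bound holds at $0$.
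\end{proof}

We now choose a curve through the fixed points. Let $(H,E)$ be the coordinates of $f^n-{\rm id}$ in an orthonormal basis, and suppose that $\nabla H\ne0$ on $\cC=\{H=0\}$. On $\cC$ put
\[
u=-\log|E|,\qquad\Omega(t)=\{u>t\},\qquad\nu_t=dd^c\max(-u,-t).
\]
By \eqref{filt}, $\Omega(t)$ is relatively compact for $t\ge0$. The zeros of $E|\cC$ are the fixed points of $f^n$, with their multiplicities. So $u-t$ is the sum of the Green functions of $\Omega(t)$ with these poles. Writing $\omega_t^z$ for the harmonic measure of $\Omega(t)$ at $z$, we get
\begin{equation}\label{sweep}
\nu_t=\sum_{z\in\Fix(f^n)}\mult_n(z)\,\omega_t^z.
\end{equation}

\begin{lemma}\label{flux}
For every $\eps>0$ there is $r>0$ such that, for all large $n$ and every $S\subset\Fix(f^n)$, the basis can be chosen with the following properties.
\begin{itemize}
\item[(a)] $\nabla H\ne0$ on $\cC$, and the points of $S$ with $\|\nabla H\|\ge1/20$ carry at least half of the total multiplicity of $S$.
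\item[(b)] $\nu_t(B_n(q,2r))\le te^{\eps n}$ for all $t\ge1$ and all Bowen balls $B_n(q,2r)$.
\end{itemize}
\end{lemma}

\begin{proof}
At every point $Df^n$ has an eigenvalue of modulus at most $1/2$, so $\|Df^n-{\rm Id}\|\ge1/2$. Let $W$ be the set of points whose first $n$ iterates stay in $4\bB$. It is covered by $e^{Cn}$ balls on each of which some entry of $Df^n-{\rm Id}$ is nearly constant and bounded away from zero. Hence $\int_W\|f^nz-z\|^{-1}\,d{\rm vol}\le e^{Cn}$.

Choose the basis at random. The mean of $|H(z)|^{-1}$ is $2\|f^nz-z\|^{-1}$. At any given point, $\|\nabla H\|<1/20$ has probability at most $1/100$. By Sard's theorem for $[H:E]$, almost surely $\nabla H\ne0$ on $\cC$. So some basis satisfies (a) together with $\int_W|H|^{-1}\,d{\rm vol}\le e^{Cn}$.

Let $r$ be so small that \eqref{vol} holds with $\eps/2$ for the radius $8r$. Take a smooth cutoff $0\le\varrho\le1$ which equals $1$ on the unit ball and is supported in its double. Put $\varrho_s(z)=\prod_{j=0}^n\varrho((f^jz-f^jq)/s)$. For $s=2r$ and $s=4r$ we have $-Cn\beta\le dd^c\varrho_s\le Cn\beta$.

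Note that $\log(1/|H|)\le T+e^{-T}/|H|$ for every $T$, and that $\beta\wedge\beta\le e^{Cn}{\rm vol}$ on $W$. Taking for $T$ a large multiple of $n$, we get from the Poincar\'e--Lelong formula and \eqref{vol}
\[
\int_{\cC\cap B_n(q,4r)}\beta\le\int\log|H|\,dd^c\varrho_{4r}\wedge\beta\le Cn\int_{B_n(q,8r)}\big|\log|H|\big|\,\beta\wedge\beta\le Cn^4e^{\eps n/2}.
\]
Finally, $\nu_t(B_n(q,2r))\le\int_\cC\max(-u,-t)\,dd^c\varrho_{2r}\le Ctn^5e^{\eps n/2}$.
\end{proof}

We also need a consequence of Doob's maximal and upcrossing inequalities.
\begin{itemize}
\item[(D)] Given $C_1$, $\delta$ and $l$, there are $C_2$ and $I_0\ge1$ as follows. Consider at most $l$ continuous submartingales, bounded above by $C_1n$ and starting above $-C_1n$. With probability at least $0.9$, all of them stay above $-C_2n$, and there are at most $I_0$ nonoverlapping time intervals on which one of them oscillates by more than $\delta n$.
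\end{itemize}

We can now prove the main result.

\begin{theorem}\label{main}
Let $f$ be a polynomial automorphism of $\bC^2$ of dynamical degree $d\ge2$ with $|\det Df|\le d^{-2}$. For every $\eta>0$ there is $r>0$ such that for all large $n$ and all $p\in K$,
\[
\sum_{z\in\Fix(f^n)\cap B_n(p,r)}\mult_n(z)<e^{\eta n}.
\]
\end{theorem}

\begin{proof}
Assume $\eta\le1$. Below, $C_1$ and $C_3$ are constants depending only on $f$. Put $\delta=\eta/(100(C_3+2))$, and let $J$ be the set of multiples of $\lfloor\delta n\rfloor$ in $[0,n)$. Its cardinality is bounded in terms of $\delta$. Take $C_2$ and $I_0$ from (D) for $2\card J+1$ submartingales, and put
\[
I=10I_0,\qquad\theta=\frac\eta{2I+2},\qquad\eps=\frac\theta4,\qquad u_i=e^{i\theta n}\quad(1\le i\le I+1).
\]
Let $r$ be given by Lemma~\ref{flux}. Suppose that $n$ is large and that $S=\Fix(f^n)\cap B_n(p,r)$ has total multiplicity at least $e^{\eta n}$. Choose $\cC$ by Lemma~\ref{flux}.

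\emph{Step 1: Brownian motion.} Give each component of $\Omega(0)$ its hyperbolic metric of curvature $-1$. Let $Z$ be Brownian motion with generator the hyperbolic Laplacian $\Delta$. We start it at a random point of $S$ with $\|\nabla H\|\ge1/20$, chosen proportionally to multiplicity. Let $T(t)$ be the exit time from $\Omega(t)$. By \eqref{sweep} and Lemma~\ref{flux}, for $1\le t\le u_{I+1}=e^{\eta n/2}$,
\begin{equation}\label{spread}
{\rm Prob}\big(Z_{T(t)}\in B_n(q,2r)\big)\le2e^{(\eps-\eta/2)n}\quad\text{for every }q.
\end{equation}

The holomorphic vector field $X=(\partial_yH,-\partial_xH)$ is tangent to $\cC$ and has no zeros there. Define
\[
\Phi=\log\|X\|_{\rm hyp},\qquad\ell_j=\log\|Df^jX\|,\qquad g_j=\log\gamma\circ f^j.
\]
The curvature equation reads $\Delta\Phi=1$, and the functions $\ell_j,g_j$ are subharmonic. The complex flow of $X$ from a point of $\overline{\Omega(1)}$ stays in $\Omega(0)$ for times of modulus less than $cL^{-2n}$. By the Schwarz lemma, $\Phi\le C_1n$ on $\overline{\Omega(1)}$. Also $\|X\|\le C\|X\|_{\rm hyp}$, so $\Phi(Z_0)\ge-C$. Therefore the mean of $T(1)$ is $O(n)$, and $T(1)\le n^2$ with probability $1-o(1)$.

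Up to time $T(u_1)$ the motion visits only almost periodic points. So (D) applies to $\Phi(Z)$, $\ell_j(Z)$ and $g_j(Z)$, $j\in J$, stopped at that time. Call the stage $[T(u_{i+1}),T(u_i)]$ \emph{calm} if each of them oscillates on it by at most $\delta n$. For some $1\le i\le I$, with probability at least $0.8$ the $i$-th stage is calm and all these processes stay above $-C_2n$. Fix this $i$.

By \eqref{gamma} and \eqref{shift}, the almost periodic points $w$ with $\min_{0\le j<n}g_j(w)\le\eta n/10$ are covered by $Cne^{2\eta n/5}$ balls $B_n(\cdot,2r)$. By \eqref{spread}, with probability $1-o(1)$ the point $Z_{T(u_{i+1})}$ avoids these balls and $B_n(p,2r)$. By the strong Markov property there is thus a point $z\in\cC$ such that:
\begin{itemize}
\item[(i)] $z\notin B_n(p,2r)$, and $z$ is joined to $S$ by a path on which $u\ge u_{i+1}$;
\item[(ii)] $\ell_0(z)\ge-C_2n$, and $g_j(z)>\eta n/10$ for $0\le j<n$;
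\item[(iii)] with probability at least $0.7$, the motion from $z$ until its exit from $\Omega(u_i)$ is calm and lasts at most $n^2$.
\end{itemize}
We show that its exit distribution $\omega=\omega^z_{u_i}$ is both spread out and concentrated.

\emph{Step 2: $\omega$ is spread out.} Let $\chi\colon\bD\to\Omega(0)$ be a universal covering map of the component of $z$, with $\chi(0)=z$. The maps $f^j\chi$, $0\le j\le n$, take values in $\bB$. Hence the lift of the path in (i) leaves the disc $\{|\zeta|\le cr\}$. A path of this size has harmonic measure bounded below, seen from any point of $\frac12\bD$. As $u\circ\chi$ is positive and superharmonic, it follows that
\begin{equation}\label{deep}
u\circ\chi\ge cu_{i+1}\quad\text{on }\tfrac12\bD.
\end{equation}
By (ii) we also have $\|\chi'(0)\|=2e^{\ell_0(z)-\Phi(z)}\ge e^{-Cn}$.

Let $V$ be the image under $\chi$ of the disc of radius $c\|\chi'(0)\|$ about $0$, with $c$ small. On $\partial V$ we have $\|w-z\|\ge e^{-Cn}$. The Green function $G$ of $\Omega(u_i)$ with pole $z$ satisfies $G(w)\le\log(2R/\|w-z\|)$, so $G\le Cn$ on $\partial V$. By \eqref{deep} and the maximum principle,
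\[
G\le\frac{Cn}{u_{i+1}}(u-u_i)\quad\text{on }\Omega(u_i)\setminus V.
\]
Both sides vanish on $\partial\Omega(u_i)$. Comparing normal derivatives gives $\omega\le Cn\,\nu_{u_i}/u_{i+1}$. Thus Lemma~\ref{flux} yields
\begin{equation}\label{spread2}
\omega(B_n(q,2r))\le Cne^{(\eps-\theta)n}\quad\text{for every }q.
\end{equation}

\emph{Step 3: $\omega$ is concentrated.} By \eqref{deep}, Lemma~\ref{bottom} applies to $\chi$. Replacing the time it provides by a nearby element of $J$, we find $k\in J$ with
\[
\ell_k(z)-\Phi(z)+g_k(z)\le C_3\delta n.
\]
Put $\sigma=e^{(C_3+3)\delta n}/\gamma(f^kz)$, so that $\sigma\ge L^{-2n}$. Let $A$ be the path component of $z$ in the set of $w\in\cC$ with
\[
u(w)\ge u_i,\qquad\|f^kw-f^kz\|\le\sigma/2,\qquad|g_j(w)-g_j(z)|\le\delta n\quad(j\in J).
\]

The derivative of $f^k|\cC$ with respect to the hyperbolic metric has norm $e^{\ell_k-\Phi}$. While the motion from $z$ is calm, this is at most $\sigma e^{-\delta n}$. Stop the martingale $f^k(Z)$ when calmness fails, when $Z$ leaves $\Omega(u_i)$, or at time $n^2$. Its quadratic variation is at most $Cn^2\sigma^2e^{-2\delta n}$, so it moves by more than $\sigma/2$ with probability $o(1)$. Together with (iii) this gives $\omega(A)\ge1/2$.

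We apply Proposition~\ref{thin} to $f^kA$, with the ball $B(f^kz,\sigma)$ and $\kappa=\eta/20$. The points of $A$ are almost periodic, so $f^{k+n}A\subset B(f^kz,\sigma)$. It remains to check \eqref{thinhyp}. By (ii) and the definition of $A$, every $w\in A$ satisfies
\begin{equation}\label{notfat}
\log\gamma(f^jw)\ge\frac{\eta n}{10}-C_3\delta n\quad(0\le j\le2n),\qquad\sigma\gamma(f^{k+n}w)\le Ce^{(C_3+4)\delta n}.
\end{equation}
Suppose that \eqref{thinhyp} fails at $f^jw$, where $k\le j\le k+n$. Then $B(f^jw,e^{-\kappa n})$ stays within distance $1$ of the orbit of $w$ until time $k+n$, and ends within $4\sigma$ of $f^{k+n}w$. By the Schwarz lemma and \eqref{gamma}, the concentric ball of radius $ce^{-\kappa n-(C_3+4)\delta n}$ stays within distance $1$ for $n$ further steps. By \eqref{gamma} again,
\[
\log\gamma(f^jw)\le\frac{\eta n}{20}+(C_3+4)\delta n+C.
\]
This contradicts \eqref{notfat}, by the choice of $\delta$. So \eqref{thinhyp} holds.

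By Proposition~\ref{thin} and \eqref{shift}, the set $A$ is covered by $e^{\eps n}$ balls $B_n(\cdot,2r)$. Now \eqref{spread2} gives
\[
\tfrac12\le\omega(A)\le Cne^{(2\eps-\theta)n}=Cne^{-\theta n/2},
\]
which is false for large $n$.
\end{proof}

\begin{remark}{\rm
Condition \eqref{diss} was used in Step 2 of Lemma~\ref{wiman}. Elsewhere $|b|<1$ is enough. Passing to $f^{-1}$ gives the theorem for $|b|\ge d^2$. We leave the range $d^{-2}<|b|<d^2$ open.
}\end{remark}

\section{Topological pressure and asymptotic distribution of periodic points}

Let $\Lambda\subset K$ be a nonempty compact invariant set, and let $\cM$ be the space of invariant probability measures on $\Lambda$. For $\varphi\in C(\Lambda,\bR)$ write $S_n\varphi=\sum_{j<n}\varphi\circ f^j$ and
\[
Z_n(\varphi)=\sum_{z\in\Fix(f^n)\cap\Lambda}\mult_n(z)\exp S_n\varphi(z).
\]
All statements below remain true, with the same proofs, if the multiplicities are omitted.

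\begin{theorem}\label{pressure}
Assume \eqref{diss}. For every $\varphi\in C(\Lambda,\bR)$,
\begin{equation}\label{upper}
\limsup_{n\to\infty}\frac1n\log Z_n(\varphi)\le P_{\rm top}(\varphi).
\end{equation}
Suppose that $\Lambda=K$, or that $f$ is real and $\Lambda=K\cap\bR^2$. Then equality holds whenever $P_{\rm top}(\varphi)>\max_{\mu\in\cM}\int\varphi\,d\mu$.
\end{theorem}

\begin{proof}
Given $\eta>0$, take $r$ as in Theorem~\ref{main}, and so small that $\varphi$ varies by at most $\eta$ at distance $r$. Let $F_n$ be a maximal $(n,r)$-separated subset of $\Fix(f^n)\cap\Lambda$. The balls $B_n(p,r)$, $p\in F_n$, cover $\Fix(f^n)\cap\Lambda$. Hence
\[
Z_n(\varphi)\le e^{2\eta n}\sum_{p\in F_n}\exp S_n\varphi(p),
\]
and \eqref{upper} follows.

For the converse, let $\mu$ be ergodic with $h_\mu(f)+\int\varphi\,d\mu$ close to $P_{\rm top}(\varphi)$. By hypothesis $h_\mu(f)>0$, so $\mu$ is hyperbolic by Ruelle's inequality. By Katok's horseshoe theorem there are horseshoes on which the pressure of a continuous extension of $\varphi$ is at least $h_\mu(f)+\int\varphi\,d\mu-\eta$. See \cite[Theorem S.5.9]{KH} for surfaces and \cite{ACW} for higher dimensions. In the two cases considered, such a horseshoe lies in $\Lambda$, because its orbits are bounded. On a horseshoe the periodic sums compute the pressure \cite{KH}.
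\end{proof}

\begin{theorem}\label{real}
Let $f$ be a polynomial automorphism of $\bR^2$ of dynamical degree $d\ge2$ with $|\det Df|\le d^{-2}$. Then \eqref{bowen} holds.
\end{theorem}

\begin{proof}
Apply Theorem~\ref{pressure} to $\Lambda=K\cap\bR^2$ and $\varphi=0$. If the entropy is zero, \eqref{upper} alone suffices. If $\Lambda$ is empty, both sides are zero by convention.
\end{proof}

\begin{example}{\rm
Let $f(x,y)=(a-x^2-by,x)$ with $a\in\bR$ and $0<|b|\le1/4$, and suppose that $f$ has a real periodic point. Then its Artin--Mazur zeta function
\[
\exp\sum_{n\ge1}\frac{s^n}n\card\big(\Fix(f^n)\cap\bR^2\big)
\]
has radius of convergence exactly $\exp(-h_{\rm top}(f|K\cap\bR^2))$. This includes parameters with homoclinic tangencies or with infinitely many sinks.
}\end{example}

The entropy map $\mu\mapsto h_\mu(f)$ is upper semi-continuous on $\cM$ by Newhouse's theorem \cite{New}. Hence, by \cite[Theorem 9.12]{Wal},
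\begin{equation}\label{dual}
h_\mu(f)=\inf_{\psi\in C(\Lambda,\bR)}\Big(P_{\rm top}(\psi)-\int\psi\,d\mu\Big).
\end{equation}
When $Z_n(\varphi)>0$, define the invariant probability measure
\[
\sigma_n=\frac1{Z_n(\varphi)}\sum_{z\in\Fix(f^n)\cap\Lambda}\mult_n(z)\exp(S_n\varphi(z))\,\delta_z.
\]

\begin{theorem}\label{equi}
Assume \eqref{diss}, and suppose that $\frac1{n_k}\log Z_{n_k}(\varphi)\to P_{\rm top}(\varphi)$ along a sequence $n_k\to\infty$. Then every weak$*$ accumulation point of $(\sigma_{n_k})$ is an equilibrium state of $\varphi$. In particular, under the hypotheses for equality in Theorem~\ref{pressure}, a unique equilibrium state is a Bowen measure, that is, the limit of a subsequence of $(\sigma_n)$.
\end{theorem}

\begin{proof}
By Jensen's inequality, $Z_n(\psi)\ge Z_n(\varphi)\exp(n\int(\psi-\varphi)\,d\sigma_n)$. If $\mu$ is an accumulation point, then \eqref{upper} gives
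\[
P_{\rm top}(\psi)-\int\psi\,d\mu\ge P_{\rm top}(\varphi)-\int\varphi\,d\mu
\]
for every $\psi$. Now apply \eqref{dual}.
\end{proof}

\section{Large deviations}

We finally bound the weight of the periodic orbits with prescribed statistics. For $z\in\Fix(f^n)$ let $\mu_z=\frac1n\sum_{j<n}\delta_{f^jz}$.

\begin{theorem}\label{ld}
Assume \eqref{diss}. For every $\varphi\in C(\Lambda,\bR)$ and every closed $\cK\subset\cM$,
\[
\limsup_{n\to\infty}\frac1n\log\sum_{z\in\Fix(f^n)\cap\Lambda,\ \mu_z\in\cK}\mult_n(z)\exp S_n\varphi(z)\le\sup_{\mu\in\cK}\Big(h_\mu(f)+\int\varphi\,d\mu\Big).
\]
\end{theorem}

\begin{proof}
Let $s$ exceed the right side. By \eqref{dual} and compactness there are $\psi_1,\dots,\psi_l$ such that every $\mu\in\cK$ satisfies $P_{\rm top}(\psi_i)+\int(\varphi-\psi_i)\,d\mu<s$ for some $i$. Applying this to the measures $\mu_z$, we see that the sum is at most
\[
\sum_{i=1}^le^{n(s-P_{\rm top}(\psi_i))}Z_n(\psi_i).
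\]
By \eqref{upper}, its exponential growth rate is at most $s$.
\end{proof}

\end{document}
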